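\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{claim}[lem]{Claim}
\newenvironment{cproof}{\begin{proof}\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}

\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathbb F_p}
\newcommand{\D}{\mathcal D}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\lrar}{\longrightarrow}

\title{Profinite rigidity of free groups and surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated residually finite group with the same finite quotients as a free group or a surface group is isomorphic to it. The free case answers a question of Remeslennikov. In the surface case the finite solvable quotients suffice, which removes the hypotheses $\cd(G)=2$ and $b_2^{(2)}(G)=0$ from a theorem of Jaikin-Zapirain and Morales.

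As consequences, we show that every lattice in $\PSL_2(\R)$ is profinitely rigid and we complete the proof of Mel'nikov's surface group conjecture.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Profinite rigidity}
A finitely generated residually finite group is {\bf profinitely rigid} if its finite quotients distinguish it from all other finitely generated residually finite groups. Remeslennikov asked whether free groups have this property \cite[Question 15]{NRR79}. The same question is well known for {\bf surface groups}, which here are the fundamental groups of closed surfaces of negative Euler characteristic. Our main result, Theorem \ref{main}, answers both questions.

Free groups will be recognised by their cohomological dimension, as in Stallings' theorem \cite{Sta68}. The difficulty is to see in the profinite completion $\widehat G$ that a given non-free group $G$ has dimension at least two. We first do so for certain graphs of free groups. Call a $G$-tree {\bf admissible} if
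\begin{enumerate}
\item[(T1)] the action is cocompact, and the vertex and edge stabilisers are finitely generated free groups;
\item[(T2)] no non-trivial element of $G$ fixes two distinct edges; and
\item[(T3)] every finite-index subgroup of a vertex stabiliser $G_v$ contains $U\cap G_v$ for some finite-index subgroup $U\leq G$.
\end{enumerate}

\begin{thmA}\label{graphs}
Let $G$ be a group with an admissible tree. If $\cd_p(\widehat G)\leq 1$ for some prime $p$, then $G$ is free.
\end{thmA}

We then construct such trees for residually finite rationally solvable (RFRS) groups, whose definition is recalled in Section \ref{sec:rfrs}. This gives a profinite form of Stallings' theorem.

\begin{thmA}\label{stallings}
Let $G$ be a finitely generated virtually RFRS group. If $\cd_p(\widehat G)\leq 1$ for some prime $p$, then $G$ is virtually free.
\end{thmA}

Jaikin-Zapirain \cite{Jai23} showed that any counterexample to the rigidity of a free or surface group would be RFRS. This leads to the following.

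\begin{thmA}\label{main}
Let $G$ be a finitely generated group.
\begin{enumerate}
\item If $G$ is residually finite and has the same finite quotients as a free group $F$ of finite rank, then $G\cong F$.
\item If $G$ is residually finite and has the same finite quotients as a surface group $S$, then $G\cong S$.
\item If $G$ is residually-(finite solvable) and has the same finite solvable quotients as a surface group $S$, then $G\cong S$.
\end{enumerate}
\end{thmA}

Jaikin-Zapirain and Morales \cite[Theorem 2]{JM23} proved (2) and (3) when $\cd(G)=2$ and $b_2^{(2)}(G)=0$. We show that these two conditions always hold and then apply their theorem. Parts (1) and (2) were also known for lattices in connected Lie groups, by Bridson--Conder--Reid \cite{BCR16}, and for limit groups, by Wilton \cite{Wil18,Wil21}. See Morales \cite{Mor24} for groups with abelian hierarchies and Wang \cite{Wan26} for doubles of free groups.

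The strongest general restrictions on a group as in (1) came from the recent solutions of the strong parafree conjecture by Tursunbaev--Ignatev \cite{TI26} and Ionin--Ivanov--Kuzminskiy--Mikhailov \cite{IIKM26}. Together with \cite{Jai23}, they show that such a group is virtually free-by-cyclic, and \cite{IIKM26} shows that it is hyperbolic and virtually special.

We do not know whether (3) holds for free groups. The finite quotients constructed in the proof of Theorem \ref{graphs} need not be solvable.

\subsection{Fuchsian groups}
Bridson--McReynolds--Reid--Spitler \cite{BMRS21} proved that certain arithmetic triangle groups are profinitely rigid. Theorem \ref{main} extends this to all lattices.

\begin{thmA}\label{fuchsian}
Every lattice in $\PSL_2(\R)$ is profinitely rigid.
\end{thmA}

\subsection{Mel'nikov's conjecture}
The next statement is known as Mel'nikov's surface group conjecture (see \cite[Conjecture 2]{JM23}).

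\begin{thmA}\label{melnikov}
Let $G$ be an infinite, finitely generated, residually finite group in which every subgroup of finite index is a one-relator group. Then $G$ is free, a surface group or a solvable Baumslag--Solitar group.
\end{thmA}

Gardam--Kielak--Logan \cite{GKL23} proved this for two-generator groups, and \cite{JM23} reduced the remaining cases to that of a projective profinite completion. Theorem \ref{stallings} settles that case.

\subsection{The methods and their sources}
We outline the two main arguments.

{\bf Producing second cohomology:} As in \cite{JM23}, we study the module $H^2(G;\p[G])$. To prove Theorem \ref{graphs} we need a non-zero map from it to a finite module. Finitely presented modules over free groups have many such maps (compare Garrido--Jaikin-Zapirain \cite{GJ23}), so the problem is to make the choices at adjacent vertices agree.

We first cut the edge groups as far as possible (Claim \ref{tight}). This step is close to the unfolding of Diao--Feighn \cite{DF05} and to the construction of one-ended halfspaces by Mihalik--Shepherd \cite{MS23}. The key point is then Claim \ref{greendlinger}, a linear analogue of Greendlinger's lemma. It shows that any sufficiently deep finite quotients of the edge modules embed in finite modules at the vertices, which can then be glued. The strategy is modelled on the use of deep fillings to prove separability in graphs of groups, as in \cite{Wis21}.

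{\bf Producing the tree:} We apply Kielak's theorem \cite{Kie20} to a maximal invertible block of the relation matrix. This gives a virtual map onto $\Z$ whose kernel is the free product of a finitely generated group and a free group. For parafree groups that decomposition is \cite[Lemma 4.1]{TI26} (see also \cite[Section 2]{IIKM26}), and Claims \ref{bounded} and \ref{freefactor} are a version of it for all finitely generated RFRS groups. We refine it to an action on a tree, which becomes admissible for a finite-index subgroup if there are no mapping tori. The role of mapping tori here is the same as in Linton's criterion for local quasiconvexity \cite{Lin25b}. Our proofs do not depend on \cite{TI26,IIKM26,Lin25b}.

\section{Preliminaries}

Modules are left modules, and $d(A)$ is the least number of generators of a group $A$. Two finitely generated groups have the same finite (solvable) quotients exactly when their profinite (prosolvable) completions are isomorphic \cite[Corollary 3.2.8]{RZ10}. We use M.~Hall's theorem in the following form: a free group induces the full profinite topology on each finitely generated subgroup.

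\subsection{Actions on trees}
All actions on trees are without inversions. For a finitely generated group $A\neq1$ put $\kappa(A)=2d(A)-1$, and put $\kappa(1)=0$.

\begin{lem}\label{kappa}
Let a finitely generated group $A$ act on a tree with trivial edge stabilisers, and let $B_i$ be the stabilisers of representatives of the vertex orbits. Then the $B_i$ are finitely generated free factors of $A$, almost all are trivial, and $\sum_i\kappa(B_i)\leq\kappa(A)$. If equality holds, then $A$ fixes a vertex.
\end{lem}

\begin{proof}
We may assume $A\neq 1$. It is the free product of the $B_i$ and a free group, of rank $r$ say. If $m$ of the $B_i$ are non-trivial, Grushko's theorem shows that $m$ and $r$ are finite and that $\sum_i\kappa(B_i)=2d(A)-2r-m$. This is less than $\kappa(A)$ unless $r=0$ and $m=1$.
\end{proof}

Two subsets $B,B'$ of a set are {\bf nested} if one of $B,B^c$ is disjoint from one of $B',B'^c$. A family is nested if any two of its members are.

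\begin{thm}[{\cite[Theorem II.2.20]{DD89}, \cite[Theorem 2.1]{Dun79}}]\label{dunwoody}
Let $A$ be a group.
\begin{enumerate}
\item If $A$ acts on a connected graph, not necessarily locally finite, then the Boolean ring of vertex sets with finite coboundary is generated by an $A$-invariant nested family.
\item Let $\mathcal E$ be an invariant nested family of proper non-empty subsets of an $A$-set. Suppose that $\mathcal E$ is closed under complements and that only finitely many members lie between any two. Then $\mathcal E$ is the set of oriented edges of a tree on which $A$ acts, possibly with inversions. Complementation reverses edges, and $B\supseteq B'$ if and only if some oriented geodesic begins with $B$ and ends with $B'$.
\end{enumerate}
\end{thm}

\subsection{RFRS groups and Novikov rings}\label{sec:rfrs}
A group $G$ is {\bf RFRS} if it has a chain $G=G_0\geq G_1\geq\cdots$ of finite-index normal subgroups, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\Q)$. The quotients $G/G_i$ are solvable. RFRS groups are torsion-free and their subgroups are RFRS.

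\begin{thm}[{\cite[Theorem 1.1]{Jai23}}]\label{genus}
A group $G$ as in any part of Theorem \ref{main} is RFRS and is residually-$p$ for every prime $p$.
\end{thm}

If $G$ is RFRS, then $\Q[G]$ embeds in its Linnell division ring $\D$. For $K\leq G$ let $\D_K$ be the division closure of $\Q[K]$ in $\D$. Elements of $G$ in distinct cosets $Kg$ are left linearly independent over $\D_K$. This is the {\bf Linnell property} (see \cite[Section 2]{JL25}).

Given an epimorphism $\varphi\colon H\to\Z$, the Novikov ring $\widehat{\Q[H]}^{\varphi}$ consists of the formal sums $\sum_{a\in H}\lambda_aa$ which, for each $n$, have only finitely many non-zero terms with $\varphi(a)\leq n$.

\begin{thm}[Kielak]\label{kielak}
Let $G$ be an infinite finitely generated RFRS group. Let $M$ be the $\Q[G]$-module presented by a square matrix that is invertible over $\D$. Then there are a finite-index subgroup $H\leq G$ and an epimorphism $\varphi\colon H\to\Z$ with
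\[
\widehat{\Q[H]}^{\varphi}\otimes_{\Q[H]}M=0=\widehat{\Q[H]}^{-\varphi}\otimes_{\Q[H]}M .
\]
\end{thm}

This is \cite[Theorem 5.2]{Kie20} for a complex of length one. That theorem gives the vanishing on a non-empty open subset of $H^1(H;\R)\neq0$ invariant under non-zero scalars, and such a subset contains $\pm\varphi$ for some epimorphism $\varphi$.

\subsection{Modules over free groups}
Fix a prime $p$. The following known fact is a linear version of M.~Hall's theorem.

\begin{lem}\label{hall}
Let $F$ be a finitely generated free group, $N$ a finitely presented $\p[F]$-module and $N_0\subseteq N$ a finite subset. Then $N_0$ maps injectively to some finite quotient module of $N$.
\end{lem}

\begin{proof}
Take a finite presentation with generators $n_1,\dots,n_s$. Choose $\ell$ so that the relators, and expressions for the elements of $N_0$, involve only the $gn_i$ with $|g|\leq\ell$. Let $W\subseteq N$ be the span of these $gn_i$. Each basis element $x$ of $F$ restricts to an isomorphism $W\cap x^{-1}W\to xW\cap W$, which we extend to an automorphism of $W$. This defines a new action $*$ of $F$ on $W$. Induction on $|g|$ gives $g*n_i=gn_i$ for $|g|\leq \ell$. Hence $n_i\mapsto n_i$ defines a module map $N\to W$ that is the identity on $W$.
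\end{proof}

For a finitely generated free group $F\neq1$, let $\partial F$ be its space of ends and put
\[
C(F)=\{\text{locally constant functions }\partial F\to\p\}/\{\text{constants}\}\neq 0.
\]
If $F$ acts freely and cocompactly on a tree $X$, then $C(F)$ is naturally isomorphic to $H^1_c(X;\p)$. In particular, it is a finitely presented $\p[F]$-module. A finitely generated subgroup $1\neq A\leq F$ gives an inclusion $\partial A\subseteq\partial F$ and so a restriction map $C(F)\to C(A)$.

\subsection{Cohomology of graphs of free groups}
Let $T$ be a $G$-tree satisfying (T1) in which all vertex and edge stabilisers are non-trivial. Write $E_v$ for the set of edges at a vertex $v$. For $\xi\in C(G_v)$ and $e\in E_v$, write $\xi|_e\in C(G_e)$ for the restriction. Fix an invariant orientation, and let $\varepsilon(v,e)$ be $1$ if $e$ starts at $v$ and $-1$ if it ends there. Put
\begin{equation}\label{defM}
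M=\coker\Big(\bigoplus_{v}C(G_v)\lrar\bigoplus_{e}C(G_e)\Big),
\end{equation}
where the sums run over all vertices and edges of $T$, and $\xi\in C(G_v)$ is sent to $\sum_{e\in E_v}\varepsilon(v,e)\,\xi|_e$.

\begin{lem}\label{H2}
For every finite-index subgroup $U\leq G$ and every $\p[U]$-module $V$, the group $H^2(U;V)$ is isomorphic to the coinvariants $(M\otimes_{\p}V)_U$.
\end{lem}

\begin{proof}
Realise the splitting by a finite graph of finite graphs, with universal cover $Y$. This is a contractible $2$-complex on which $U$ acts freely and cocompactly. Thus $H^*(U;V)$ is computed by the complex $(C^*_c(Y;\p)\otimes V)_U$, and right exactness gives $H^2(U;V)\cong(H^2_c(Y;\p)\otimes V)_U$.

The union of the vertex trees $Y_v$ is closed in $Y$, with complement $\bigsqcup_eY_e\times(0,1)$. So there is an exact sequence
\[
\bigoplus_vH^1_c(Y_v;\p)\lrar\bigoplus_eH^1_c(Y_e;\p)\lrar H^2_c(Y;\p)\lrar0 .
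\]
The attaching maps $Y_e\to Y_v$ are proper and induce the inclusions $\partial G_e\subseteq\partial G_v$. Hence the first map is the one in \eqref{defM}, and $H^2_c(Y;\p)\cong M$.
\end{proof}

The next lemma is the usual goodness argument \cite[Section I.2.6]{Ser97}.

\begin{lem}\label{good}
Suppose that $G$ has an admissible tree and that $\cd_p(\widehat G)\leq1$. Then $H^2(U;V)=0$ for every finite-index $U\leq G$ and every finite $\p[U]$-module $V$.
\end{lem}

\begin{proof}
The hypotheses pass to $U$, so assume $U=G$. By the Mayer--Vietoris sequence, a class $\alpha\in H^2(G;V)$ comes from classes $\beta_e\in H^1(G_e;V)$, one for each orbit of edges. Each $\beta_e$ vanishes on a finite-index subgroup of $G_e$. By (T3) and Hall's theorem, there is a finite-index normal subgroup $G'\leq G$ such that each $\beta_e$ vanishes on $G'\cap G_e$. By normality the same holds for the conjugates of the $\beta_e$. Naturality of the sequence gives $\alpha|_{G'}=0$.

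The extension $1\to V\to E\to G\to1$ defined by $\alpha$ therefore has a finite-index normal subgroup $E'$ with $E'\cap V=1$. So $\alpha$ is inflated from the finite quotient $E/E'V$ of $G$, and it lies in the image of $H^2(\widehat G;V)=0$.
\end{proof}

\section{The proof of Theorem \ref{graphs}}

Suppose that $G$ is not free. By Grushko's theorem it has a finitely generated free factor $G'$ that is freely indecomposable and not cyclic. The $G'$-stabilisers of vertices and edges are free factors of the $G$-stabilisers, by Kurosh's theorem. So the minimal $G'$-subtree is admissible. Moreover $\widehat{G'}$ is a retract of $\widehat G$. We may thus assume that $G$ is freely indecomposable and not cyclic.

Among the minimal admissible $G$-trees, choose $T$ for which
\[
\kappa(T)=\sum_{e}\kappa(G_e)
\]
is least, where $e$ runs over representatives of the edge orbits. As $G$ is not free, $T$ is not a point. All edge stabilisers are non-trivial and every vertex has at least two edges. By (T2), every vertex stabiliser is non-abelian.

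In the next three claims we fix a vertex $v$ and write $F=G_v$ and $E=E_v$. Let $X$ be the Cayley tree of $F$ for some basis. For $e\in E$ let $X_e\subseteq X$ be the minimal $G_e$-subtree, whose set of ends is $\partial G_e$.

The pairs $(x,e)$ with $x$ a vertex of $X_e$ form a finite number $m$ of $F$-orbits. So every vertex lies in at most $m$ of the trees $X_e$. If $X_e\cap X_{e'}$ has more than $m^2$ vertices, then by the pigeonhole principle some non-trivial element of $F$ fixes both $e$ and $e'$. With $L=m^2$, condition (T2) therefore gives:
\begin{equation}\label{overlap}
\text{a segment of $X$ of length $L$ lies in at most one $X_e$.}
\end{equation}

A {\bf cut} is a proper non-empty clopen subset $B\subset\partial F$. It {\bf splits} $e\in E$ if $\partial G_e$ meets both $B$ and $B^c$.

\begin{claim}\label{nested}
Suppose that some cut splits at most one $e\in E$. Then $F$ acts on a tree $\Delta$ with trivial edge stabilisers, one orbit of edges and no fixed vertex, so that each edge lies in at most one of the minimal $G_e$-subtrees $\Delta_e$, $e\in E$.
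\end{claim}

\begin{cproof}
If some cut $B_0$ splits no element of $E$, put $A=F$ and $E'=E$. Otherwise choose a cut $B_0$ that splits only $e_0$, and put $A=G_{e_0}$ and $E'=E\setminus\{e_0\}$. Form a connected $A$-graph $X'$ from $X$ by adding, for each $e\in E'$, a new vertex joined to all the vertices of $X_e$.

A vertex set with finite coboundary in $X'$ determines a clopen subset of $\partial F$ that splits no element of $E'$. This assignment is a homomorphism of Boolean rings, and its image contains $B_0$. Indeed, take a vertex set of $X$ with finite coboundary whose set of ends is $B_0$, and add the new vertices of those $e\in E'$ with $\partial G_e\subseteq B_0$. Only finitely many $X_e$ contain an edge of the original coboundary. Each of these with $e\in E'$ has only finitely many vertices on the side opposite to its new vertex. So the coboundary remains finite.

By Theorem \ref{dunwoody}(1), there is a cut $B$ that splits no element of $E'$ and is nested with its $A$-translates. It is also nested with $gB$ for $g\in F\setminus A$. In this case $ge_0\neq e_0$, so we can choose $B'\in\{B,B^c\}$ disjoint from $\partial G_{ge_0}$ and $B''\in\{gB,gB^c\}$ disjoint from $\partial G_{e_0}$. Then $B'\cap B''$ splits no element of $E$. By the case we are in, it is empty.

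We check the finiteness condition of Theorem \ref{dunwoody}(2) for the translates of $B$ and $B^c$. Let $Y\subset X$ be a finite subtree such that the ends of each component of $X\setminus Y$ lie all in $B$ or all in $B^c$. Given cuts $B_1\subseteq B_2$, choose a finite subtree $Y'$ such that neither $B_1$ nor $B_2^c$ lies in the ends of a single component of $X\setminus Y'$. This is possible because $\partial F$ has no isolated points. If $gY\cap Y'=\emptyset$, then one of $gB,gB^c$ lies in the ends of a single such component, so neither lies between $B_1$ and $B_2$. Only finitely many $g$ remain. Taking $B_1=B_2=B$ also shows that the stabiliser of $\{B,B^c\}$ is finite, hence trivial.

We obtain an $F$-tree $\Delta$ with one orbit of edges, trivial edge stabilisers and no inversions. Choose $g\in F$ with attracting end in $B$ and repelling end in $B^c$. Then $g^nB\subsetneq B$ for large $n$, so $g$ is hyperbolic on $\Delta$.

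Finally, suppose that the edge given by a cut $B'$ lies in $\Delta_e$. It is then on the axis of an element of $G_e$, so $aB'\subsetneq B'$ for some $a\in G_e$. Since $B'$ and $B'^c$ are closed and infinite, the attracting end of $a$ lies in $B'$ and the repelling end lies in $B'^c$. Thus $B'$ splits $e$, and this happens for at most one $e$.
\end{cproof}

\begin{claim}\label{tight}
Every non-zero $\xi\in C(F)$ has $\xi|_e\neq0$ for at least two $e\in E$.
\end{claim}

\begin{cproof}
Otherwise a level set of $\xi$ is a cut that splits at most one edge, and we have the tree $\Delta$ of Claim \ref{nested}. Equivariantly assign a copy $\Delta_w$ of $\Delta$ to each vertex $w\in Gv$. For the other vertices $w$ of $T$ let $\Delta_w$ be a point. For $e\in E_w$ let $\Delta_{w,e}$ be the minimal $G_e$-subtree of $\Delta_w$. It is unique even if it is a point, because $G_e\neq1$.

If every $\Delta_{w,e}$ is a point, we can attach the edges of $T$ at these points. The resulting $G$-tree has an edge with trivial stabiliser on the axis of a hyperbolic element. This is impossible, since $G$ is freely indecomposable and not cyclic.

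Hence every edge of $\Delta_v$ lies in exactly one $\Delta_{v,e}$, and the pairs $(w,e)$ for which $\Delta_{w,e}$ is not a point form a single $G$-orbit. As there are no inversions, for each edge $e=[w,w']$ of $T$ at least one of $\Delta_{w,e}$ and $\Delta_{w',e}$ is a point. Their join is thus a cone on a tree. Glue all these joins to $\bigsqcup_w\Delta_w$. The result is a tree of contractible spaces, and so is contractible. Each edge of each $\Delta_w$ lies in exactly one triangle, and each triangle has exactly one such edge. Collapsing the triangles from these edges leaves a cocompact $G$-tree $T'$.

The stabilisers in $T'$ are free factors of stabilisers in $T$, so (T1) and (T3) hold. Two distinct edges of $T'$ either lie over distinct edges of $T$ or correspond to distinct vertices of some $\Delta_{w,e}$. In both cases their common stabiliser is trivial, so (T2) holds.

In passing from $T$ to $T'$, one edge group $G_e$ is replaced by the vertex groups of its action on $\Delta_{v,e}$, which has no fixed vertex. The other edge groups are unchanged. By Lemma \ref{kappa}, $\kappa(T')<\kappa(T)$. The minimal subtree of $T'$ contradicts the choice of $T$.
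\end{cproof}

The next claim shows that the non-zero restrictions in Claim \ref{tight} can be found in a list that is finite up to translation and independent of $\xi$.

\begin{claim}\label{greendlinger}
There is a set $\mathcal O_v\subseteq\bigsqcup_{e\in E}(C(G_e)\setminus\{0\})$, consisting of finitely many $F$-orbits, with the following property. For every non-zero $\xi\in C(F)$ and every $e_0\in E$, there is $e\in E\setminus\{e_0\}$ with $\xi|_e\in\mathcal O_v$.
\end{claim}

\begin{cproof}
For an oriented edge $f$ of $X$, let $\partial f$ be the set of ends that $f$ points towards. Claim \ref{tight}, applied to the indicator function of $\partial f$, shows that $f$ lies in some $X_e$. Whenever $f\subseteq X_{e_1}$, let $W(f,e_1)$ be the space of locally constant functions $\partial f\to\p$ that are constant on $\partial f\cap\partial G_e$ for every $e\neq e_1$.

This space has finite dimension. Indeed, suppose that $\eta\in W(f,e_1)$ vanishes on $\partial f\cap\partial G_e$ for the finitely many $e\neq e_1$ with $f\subseteq X_e$. For any other $e\neq e_1$, the set $\partial G_e$ lies in $\partial f$ or in its complement. So the extension of $\eta$ by zero is constant on $\partial G_e$ for all $e\neq e_1$. By Claim \ref{tight} it is constant, and $\eta=0$.

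There are finitely many $F$-orbits of pairs $(f,e_1)$. Hence there is $r$ such that every function in every $W(f,e_1)$ depends only on the first $r$ edges after $f$ on the ray to an end. Put $R=L+r+1$. Call a function $\partial F\to\p$ {\bf small} if, for some vertex $z$, its value at an end depends only on the first $R$ edges of the ray from $z$ to that end. There are finitely many $F$-orbits of small functions, and each small function is non-constant on only finitely many $\partial G_e$. Let $\mathcal O_v$ be the set of all non-zero classes $\zeta|_e$ with $\zeta$ small.

Now let $\xi$ be a non-constant locally constant function. Root $X$ at a vertex $o$ of $X_{e_0}$. For a vertex $x$, let $\partial_x$ be the set of ends whose ray from $o$ passes through $x$. Let $n\geq 1$ be least such that $\xi$ is constant on $\partial_x$ for all $x$ at distance $n$ from $o$. If $n\leq R$, then $\xi$ is small and Claim \ref{tight} gives the required $e$.

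Suppose that $n>R$. Choose $x$ at distance $n-1$ from $o$ with $\xi$ non-constant on $\partial_x$. Let $z$ and $y$ be the vertices of $[o,x]$ at distances $n-R$ and $n-R+L$ from $o$. Then $[z,y]$ has length $L$ and $[y,x]$ has length $r$. Let $f$ be the last edge of $[z,y]$, so that $\partial f=\partial_y$. Choose $e_1$ with $[z,y]\subseteq X_{e_1}$ if there is one, and otherwise choose any $e_1$ with $f\subseteq X_{e_1}$.

By the choice of $r$, the restriction of $\xi$ to $\partial_y$ is not in $W(f,e_1)$. So $\xi$ is non-constant on $\partial_y\cap\partial G_e$ for some $e\neq e_1$. The tree $X_e$ contains descendants of $y$, but by \eqref{overlap} it does not contain $[z,y]$. Hence it avoids $z$ and consists of descendants of $z$. In particular $o\notin X_e$, so $e\neq e_0$. Also $\partial G_e\subseteq\partial_z$. The function that equals $\xi$ on $\partial_z$ and vanishes elsewhere is small, and it agrees with $\xi$ on $\partial G_e$. Therefore $\xi|_e\in\mathcal O_v$.
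\end{cproof}

We now let $v$ vary. The sets $\mathcal O_v$, and the modules in the next claim, are chosen on orbit representatives and transported by $G$.

\begin{claim}\label{local}
There are $G$-equivariant families of non-zero finite quotient modules $q_e\colon C(G_e)\to V_e$, of finite $\p[G_v]$-modules $V_v$, and of injections $\iota_{v,e}\colon V_e\to V_v$ for $e\in E_v$, such that
\begin{equation}\label{relation}
\sum_{e\in E_v}\varepsilon(v,e)\,\iota_{v,e}\,q_e(\xi|_e)=0\qquad\text{for all }\xi\in C(G_v).
\end{equation}
\end{claim}

\begin{cproof}
For an edge $e=[v,w]$, the set $(\mathcal O_v\cup\mathcal O_w)\cap C(G_e)$ consists of finitely many $G_e$-orbits of non-zero elements. Lemma \ref{hall} gives a non-zero finite quotient $q_e\colon C(G_e)\to V_e$ that kills none of a set of orbit representatives, and hence kills no element of this set. Put
\[
N_v=\coker\Big(C(G_v)\lrar\bigoplus_{e\in E_v}V_e\Big),\qquad
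\xi\longmapsto\big(\varepsilon(v,e)\,q_e(\xi|_e)\big)_e .
\]
By Claim \ref{greendlinger}, if the image of $\xi$ lies in a single summand $V_{e_0}$, then $\xi=0$. So every $V_e$ with $e\in E_v$ embeds in $N_v$.

The module $\bigoplus_{e\in E_v}V_e$ is a finite sum of modules induced from finite modules over finitely generated subgroups, so it is finitely presented. Since $C(G_v)$ is finitely generated, $N_v$ is finitely presented as well. Lemma \ref{hall} gives a finite quotient $V_v$ of $N_v$ in which $V_e$ embeds for one $e$ in each $G_v$-orbit, and therefore for all $e\in E_v$.
\end{cproof}

\begin{claim}\label{glue}
There are a finite-index subgroup $U\leq G$, a finite $\p[U]$-module $W$ and a non-zero $U$-equivariant linear map $\theta\colon M\to W$, where $M$ is as in \eqref{defM}.
\end{claim}

\begin{cproof}
By (T3) there is a finite-index normal subgroup $U\leq G$ such that $U\cap G_v$ acts trivially on $V_v$ for every $v$. Lift a maximal subtree of $U\backslash T$ to a subtree $T_0\subseteq T$. Represent each remaining $U$-orbit of edges by an edge $e=[v,t_ew]$ with $v,w\in T_0$ and $t_e\in U$. The quotient of $U$ by the subgroup generated by its vertex stabilisers is free on the $t_e$.

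Let $W$ be a finite vector space with $\dim W\geq\dim V_v$ for all $v$. Every injection $V_e\to W$ extends along $\iota_{v,e}$ to an injection $V_v\to W$. Working outwards in $T_0$, choose linear injections $j_v\colon V_v\to W$ such that
\begin{equation}\label{match}
j_v\,\iota_{v,e}=j_{v'}\,\iota_{v',e}
\end{equation}
for each edge $e=[v,v']$ of $T_0$. For a remaining edge $e=[v,t_ew]$, we have two injections $V_e\to W$, namely $j_w\circ t_e^{-1}\circ\iota_{t_ew,e}$ and $j_v\circ\iota_{v,e}$. Let $t_e$ act on $W$ by an automorphism carrying the first to the second, and let the vertex stabilisers of $U$ act trivially. This makes $W$ a $U$-module.

For $u\in U$ and $v\in T_0$ put $j_{uv}(ux)=u\,j_v(x)$. This is well defined, since $U\cap G_v$ acts trivially on both $V_v$ and $W$. Now \eqref{match} holds for every edge $e$ of $T$. Write $j_e\colon V_e\to W$ for the common value. The map
\[
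\sum_ej_eq_e\colon\bigoplus_eC(G_e)\lrar W
\]
is non-zero and $U$-equivariant. By \eqref{relation} it factors through $M$.
\end{cproof}

The functional $m\otimes\lambda\mapsto\lambda(\theta(m))$ on $M\otimes W^*$ is non-zero and $U$-invariant. By Lemma \ref{H2}, $H^2(U;W^*)\neq0$. This contradicts Lemma \ref{good} and proves Theorem \ref{graphs}. \qed

\section{The proof of Theorem \ref{stallings}}

Let $\varphi\colon H\to\Z$ be an epimorphism. A subgroup $P\leq\ker\varphi$ is {\bf $\varphi$-periodic} if it is finitely generated and $u^{-1}Pu\leq P$ for some $u\in H\setminus\ker\varphi$. The following proposition makes no assumption on $\widehat G$, and we will also use it for surface groups.

\begin{pro}\label{splitting}
Let $G$ be an infinite finitely generated RFRS group. There are a finite-index subgroup $H\leq G$ and an epimorphism $\varphi\colon H\to\Z$ for which one of the following holds:
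\begin{enumerate}
\item there is a non-trivial $\varphi$-periodic subgroup;
\item $\ker\varphi$ is free, $b_2^{(2)}(H)=0$, and some finite-index subgroup of $H$ has an admissible tree.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\Gamma$ be the Cayley graph of $G$ for a finite generating set $\Sigma$. Its rational $1$-chains form the module $\Q[G]^\Sigma\subseteq\D^\Sigma$. Let $Z$ be the submodule of cycles and $\D Z$ its left $\D$-span. Choose $\Sigma_1\subseteq\Sigma$ such that the projection $\pi\colon\D^\Sigma\to\D^{\Sigma_1}$ restricts to an isomorphism on $\D Z$. Call an edge {\bf red} if its label is in $\Sigma_1$, and {\bf black} otherwise.

Choose cycles whose images under $\pi$ form a basis of $\D^{\Sigma_1}$. Theorem \ref{kielak}, applied to the matrix with these images as rows, gives $H$ and $\varphi$. Put $K=\ker\varphi$ and fix $t\in H$ with $\varphi(t)=1$. Choose a {\bf height} function $h\colon G\to\Z$ with $h(ag)=\varphi(a)+h(g)$ for $a\in H$. The height of an edge is that of its initial vertex. There are finitely many $K$-orbits of cells at each height.

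By Theorem \ref{kielak}, each red edge $e$ is a finite combination of elements of $\pi(Z)$ with coefficients in $\widehat{\Q[H]}^{\varphi}$. Truncating the coefficients gives $z\in Z$ such that $\pi(z)-e$ is supported at heights greater than $h(e)$. The support of $z$ contains a circuit through $e$. So $e$ lies on an {\bf upper circuit}, whose other red edges are all higher than $e$. Using $-\varphi$ gives a {\bf lower circuit} in the same way.

Choose these circuits $H$-equivariantly. Take $c\geq1$ such that the vertices of both circuits of $e$ have heights within $c$ of $h(e)$, and such that the heights of adjacent vertices differ by at most $c$.

Let $\Theta\subseteq\Gamma$ consist of all vertices, all black edges, and the red edges with heights in $[1,c]$. A red edge of height greater than $c$ can be replaced by the rest of its lower circuit. One of height less than $1$ can be replaced by the rest of its upper circuit. The heights of the new red edges are strictly closer to $[1,c]$, so repeating this ends with a path in $\Theta$. We call this process {\bf pushing}. It shows that $\Theta$ is connected, and that $Z$ is spanned by the upper circuits, the lower circuits and the circuits of $\Theta$.

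\begin{claim}\label{bounded}
There is $R\geq2c$ such that all vertices of all circuits of $\Theta$ have heights in $[-R,R]$.
\end{claim}

\begin{cproof}
Let $V\subseteq\D Z$ be the $\D_K$-span of the circuits of $\Theta$. The map $\pi$ is injective on $V$, and $\Theta$ has finitely many $K$-orbits of red edges. Hence $V$ has finite dimension over $\D_K$, and it is spanned by finitely many circuits $z_1,\dots,z_s$. By the Linnell property, representatives of the $K$-orbits of edges are linearly independent over $\D_K$. So every circuit of $\Theta$ is supported on $K$-translates of the edges of $z_1,\dots,z_s$. As $K$ preserves heights, the claim follows.
\end{cproof}

Let $\Gamma[a,b]$ be the subgraph consisting of the vertices with heights in $[a,b]$, the black edges between them, and the red edges with heights in $[a+c,b-c]$. Put
\[
\Gamma_n=\Gamma[n-R,n+R],\qquad\Gamma_n^+=\Gamma[n-R,n+R+1].
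\]
Define a graph $T$ as follows. Its vertices are the components of the graphs $\Gamma_n^+$, taken separately for each $n\in\Z$. Its edges of {\bf level} $n$ are the components of $\Gamma_n$. Such an edge joins the components of $\Gamma_{n-1}^+$ and $\Gamma_n^+$ that contain it. The levels of adjacent edges differ by at most one.

The group $H$ acts on $T$, shifting levels by $\varphi$. Since $K$ acts freely and cocompactly on each $\Gamma[a,b]$, the action of $H$ on $T$ is cocompact, and its stabilisers are finitely generated subgroups of $K$.

\begin{claim}
The graph $T$ is a tree.
\end{claim}

\begin{cproof}
For each cell of $\Gamma$ there are integers $\alpha\leq\beta\leq\alpha+2c$ such that the cell lies in $\Gamma[a,b]$ exactly when $a\leq\alpha$ and $\beta\leq b$. So it lies in $\Gamma_n$ for $\beta-R\leq n\leq\alpha+R$, and in $\Gamma_n^+$ for $\beta-R-1\leq n\leq\alpha+R$. Cell by cell, this gives an exact sequence of rational chain complexes
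\[
0\lrar\bigoplus_nC_*(\Gamma_n)\lrar\bigoplus_nC_*(\Gamma_n^+)\lrar C_*(\Gamma)\lrar0,
\]
whose first map is the difference of the two inclusions. The upper and lower circuits of $e$ lie in $\Gamma_{h(e)}$, and the circuits of $\Theta$ lie in $\Gamma_0$. Hence $\bigoplus_nH_1(\Gamma_n^+)\to H_1(\Gamma)$ is onto, and
\[
0\lrar\bigoplus_nH_0(\Gamma_n)\lrar\bigoplus_nH_0(\Gamma_n^+)\lrar\Q\lrar0
\]
is exact. This is the augmented chain complex of $T$.
\end{cproof}

\begin{claim}\label{freefactor}
For each $n$ there is a $K$-tree $\Delta_n$ with trivial edge stabilisers whose vertex set consists of the level $n$ edges of $T$ together with free $K$-orbits. In particular, no non-trivial element fixes two edges of the same level.
\end{claim}

\begin{cproof}
After translating by a power of $t$, we may take $n=0$. Pushing a red edge of $\Gamma_0$ never leaves $\Gamma_0$, because $R\geq2c$. So the components of $\Gamma_0$ and of $\Gamma_0\cap\Theta$ have the same vertex sets. All circuits of the connected graph $\Theta$ lie in $\Gamma_0\cap\Theta$. Collapsing each component of this subgraph to a point turns $\Theta$ into the required tree.
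\end{cproof}

From now on we assume that alternative (1) fails.

\begin{claim}\label{acyl}
There is $N\geq1$ such that no non-trivial element fixes two edges of $T$ whose levels differ by at least $N$.
\end{claim}

\begin{cproof}
Let $\Omega_n$ be the set of tuples $\omega=(e_0,\dots,e_n)$, with $e_i$ an edge of level $i$, whose stabiliser $K_\omega$ is non-trivial. Let $\kappa_n$ be the sum of the $\kappa(K_\omega)$ over representatives of the $K$-orbits. Apply Lemma \ref{kappa} to the action of each $K_\omega$ on $\Delta_{n+1}$. By induction, $\Omega_n$ has finitely many $K$-orbits, the groups $K_\omega$ are finitely generated, and $\kappa_{n+1}\leq\kappa_n$.

Choose $N\geq 1$ with $\kappa_{N+1}=\kappa_N$. By the equality case of Lemma \ref{kappa}, for each $\omega=(e_0,\dots,e_N)\in\Omega_N$ the group $K_\omega$ fixes an edge $e_{N+1}$ of level $N+1$. Then $\omega'=t^{-1}(e_1,\dots,e_{N+1})$ lies in $\Omega_N$, and $t^{-1}K_\omega t\leq K_{\omega'}$. If $\Omega_N$ were non-empty, iterating this would visit some $K$-orbit twice. We would get $t^{-j}K_\omega t^j\leq aK_\omega a^{-1}$ for some $\omega\in\Omega_N$, $j\geq1$ and $a\in K$. Then $K_\omega$ would be $\varphi$-periodic. So $\Omega_N=\emptyset$.

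An element fixing two edges whose levels differ by at least $N$ fixes the geodesic between them, which meets $N+1$ consecutive levels. As $\Omega_N=\emptyset$, conjugating by a power of $t$ shows that the element is trivial.
\end{cproof}

By Claim \ref{acyl}, each vertex stabiliser of $\Delta_0$ acts freely on $\Delta_N$ and so is free. The group $K$ is a free product of such stabilisers and a free group. Hence $K$ is free.

For $m\geq1$ put $H_m=\varphi^{-1}(m\Z)$. Let $T_m$ be the cocompact $H_m$-tree obtained from $T$ by collapsing all edges whose level is not divisible by $m$. Each vertex stabiliser of $T_m$ acts cocompactly on a collapsed subtree, in which the levels are bounded. It is therefore a finitely generated subgroup of $K$. So $T_m$ satisfies (T1).

The $H_m$-orbits of edges of $T_m$ correspond to the $K$-orbits of level $0$ edges, with the same stabilisers. Thus $H_m$ has a finite classifying $2$-complex whose number of $2$-cells does not depend on $m$. It follows that $m\,b_2^{(2)}(H)=b_2^{(2)}(H_m)$ is bounded, and so $b_2^{(2)}(H)=0$.

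By Claims \ref{freefactor} and \ref{acyl}, the $H_N$-tree $T_N$ satisfies (T2). The last claim gives (T3). It is a variant of Baumslag's theorem \cite{Bau71} that finitely generated free-by-cyclic groups are residually finite.

\begin{claim}
The group $H$ induces the full profinite topology on every finitely generated subgroup $J\leq K$.
\end{claim}

\begin{cproof}
Let $\rho\colon K\to Q$ be a homomorphism to a finite group. By Hall's theorem, it suffices to find a finite-index subgroup of $H$ that meets $J$ in $J\cap\ker\rho$.

A basis of $K$ identifies $\Hom(K,Q)$ with a power of $Q$. Let $\mu$ be the product of the uniform measures. A finitely generated free factor $A$ of $K$ is a free factor of the subgroup generated by finitely many basis elements, so $\mu$ projects to the uniform measure on $\Hom(A,Q)$. This property characterises $\mu$. Hence $\mu$ is invariant under $\Aut(K)$. It is positive on non-empty open sets.

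The action on $T$ shows that $H$ is finitely presented. Take a finite presentation on $t$ and a finite set $Y\subseteq K$. Then $K$ is generated by the sets $t^iYt^{-i}$, subject to the shifts of finitely many relators. Regard $\sigma\in\Hom(K,Q)$ as the sequence $(\sigma_i)_{i\in\Z}$ in $Q^Y$ given by $\sigma_i(y)=\sigma(t^iyt^{-i})$. Choose $\ell$ such that each relator involves at most $\ell$ consecutive indices and $J\leq\langle t^iYt^{-i}:|i|\leq\ell\rangle$.

The shift preserves $\mu$. By Poincar\'e recurrence, there are $\sigma\in\Hom(K,Q)$ and $n>2\ell$ with $\sigma_i=\sigma_{i+n}=\rho_i$ for $|i|\leq\ell$. Let $\tau$ be the $n$-periodic sequence that agrees with $\sigma$ on $[-\ell,n+\ell]$. Every block of $\ell$ consecutive terms of $\tau$ occurs in $\sigma$, so $\tau$ defines a homomorphism $K\to Q$. It agrees with $\rho$ on $J$, and $t^n$ normalises its kernel. The subgroup $\ker\tau\rtimes\langle t^n\rangle$ is as required.
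\end{cproof}

So $T_N$ is an admissible $H_N$-tree, and alternative (2) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stallings}]
We may assume that $G$ is infinite and RFRS, with chain $(G_i)$. Take $H$ and $\varphi$ from Proposition \ref{splitting}. In case (2), Theorem \ref{graphs} shows that $G$ is virtually free. It remains to exclude case (1).

Let $P\neq1$ be $\varphi$-periodic, with $u^{-1}Pu\leq P$ and $\varphi(u)\neq0$. Bars denote closures in $\widehat G$. The groups $u^{-1}Pu$ and $P$ have the same image in each finite quotient, so $u$ normalises $\overline P$. Take $1\neq a\in P$ and $i$ with $a\in G_i\setminus G_{i+1}$. Some homomorphism $G_i\to\Z$ is non-zero on $a$. So the finitely generated profinite group $\mathbf P=\overline P\cap\overline{G_i}$ maps onto $\Z_p$. Thus $H^1(\mathbf P;\p)$ is finite and non-zero.

The element $u$ normalises $\mathbf P$. After replacing $u$ by a positive power, we may assume that it acts trivially on $H^1(\mathbf P;\p)$. The extension $\overline H\to\widehat\Z$ of $\varphi$ kills $\mathbf P$ and is injective on $\overline{\langle u\rangle}\cong\widehat\Z$. Hence $\widehat G$ has a closed subgroup $\mathbf P\rtimes\widehat\Z$. The Hochschild--Serre spectral sequence gives
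\[
0\neq H^1\big(\widehat\Z;H^1(\mathbf P;\p)\big)\hookrightarrow H^2(\mathbf P\rtimes\widehat\Z;\p),
\]
which contradicts $\cd_p(\widehat G)\leq1$.
\end{proof}

\section{The proof of Theorem \ref{main}}

By Theorem \ref{genus}, $G$ is RFRS and residually-$p$ for every prime $p$. In particular it is torsion-free, and part (2) follows from part (3).

In part (1), $\widehat G$ is a free profinite group, so $\cd_p(\widehat G)\leq1$. By Theorem \ref{stallings}, $G$ is virtually free. Being torsion-free, it is free \cite{Sta68}. Its rank is determined by its finite abelian quotients, so $G\cong F$.

For part (3) we use the following result.

\begin{thm}[{\cite[Theorem 2]{JM23}}]\label{JM}
Let $G$ and $S$ be as in Theorem \ref{main}(3). If $\cd(G)=2$ and $b_2^{(2)}(G)=0$, then $G\cong S$.
\end{thm}

Let $G_0\leq G$ be a subgroup of index at most two with the same prosolvable completion as an orientable surface group. Let $(G_i)$ be a RFRS chain for $G_0$, and fix a prime $p$. Each $G_0/G_i$ is solvable, so the pro-$p$ completion $\mathbf G_i$ of $G_i$ is that of an orientable surface group of genus at least two. The open subgroups of $\mathbf G_i$ are again of this kind, and its closed subgroups of infinite index are free pro-$p$ \cite[Section I.4.5]{Ser97}. In particular, its closed abelian subgroups are procyclic.

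The $L^2$-argument in the next claim follows the one used for free completions in \cite{BR15} and \cite[Section 3]{Wan26}.

\begin{claim}\label{notori}
If $H\leq G_0$ and $\varphi\colon H\to\Z$ is onto, then every $\varphi$-periodic subgroup is trivial.
\end{claim}

\begin{cproof}
Suppose that $P\neq1$ is $\varphi$-periodic, with $u^{-1}Pu\leq P$ and $\varphi(u)\neq 0$. Put $Q=\langle P,u\rangle$. The kernel of $\varphi|_Q$ is the ascending union of the groups $u^jPu^{-j}$, so $\langle P,u^m\rangle$ has index $m$ in $Q$. Hence $m\,b_1^{(2)}(Q)\leq d(P)$ for all $m\geq1$, and $b_1^{(2)}(Q)=0$.

The group $Q$ embeds in $\mathbf G_0$. Suppose that its closure $\mathbf Q$ is not abelian. Then $\mathbf Q$ is a non-abelian free or surface pro-$p$ group, so the abelianisation of each open normal subgroup $\mathbf U$ has $\Z_p$-rank at least $|\mathbf Q:\mathbf U|$. Since $Q\cap\mathbf U$ is dense in $\mathbf U$, we get $b_1(Q\cap\mathbf U)\geq|Q:Q\cap\mathbf U|$. For a finitely generated group $Q$ and a chain of finite-index normal subgroups $Q_j$ with trivial intersection, \cite[Theorem 1.1]{LO11} gives
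\[
b_1^{(2)}(Q)\geq\limsup_j\frac{b_1(Q_j)}{|Q:Q_j|}.
\]
So $b_1^{(2)}(Q)\geq1$, a contradiction. Thus $Q$ is abelian, and it contains a subgroup $A\cong\Z^2$.

Let $R_i$ be the kernel of $A\cap G_i\to H_1(G_i;\Q)$. Then $R_{i+1}\leq R_i\leq G_{i+1}$, and $R_i/R_{i+1}$ is torsion-free because it embeds in $H_1(G_{i+1};\Q)$. So the chain $(R_i)$ stabilises. Its intersection is trivial, so $R_i=1$ for some $i$. The closure of $A\cap G_i$ in $\mathbf G_i$ is then abelian and maps onto $\Z_p^2$. This is impossible.
\end{cproof}

Apply Proposition \ref{splitting} to $G_0$. By Claim \ref{notori}, $G$ has a free-by-cyclic subgroup $H$ of finite index with $b_2^{(2)}(H)=0$. Hence $b_2^{(2)}(G)=0$. Since $G$ is torsion-free, Serre's theorem \cite[Theorem VIII.3.1]{Bro82} gives $\cd(G)=\cd(H)\leq2$. The pro-$p$ group $\mathbf G_0$ is not free, so $G$ is not free and $\cd(G)=2$ by \cite{Sta68}. Theorem \ref{JM} now gives $G\cong S$. \qed

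\section{Fuchsian groups and Mel'nikov groups}

\begin{proof}[Proof of Theorem \ref{fuchsian}]
Let $\Lambda$ be a lattice in $\PSL_2(\R)$, and let $G$ be finitely generated and residually finite with $\widehat G\cong\widehat\Lambda$. Lattices in $\PSL_2(\R)$ with isomorphic profinite completions are isomorphic \cite[Theorem 1.1]{BCR16}. So it suffices to show that $G$ is isomorphic to such a lattice. Let $\Lambda_0$ be a torsion-free normal subgroup of finite index in $\Lambda$, and let $G_0$ be the corresponding subgroup of $G$. By Theorem \ref{main}, $G_0\cong\Lambda_0$.

Suppose that $\Lambda$ is cocompact. Surface groups are good in Serre's sense, so the isomorphism of completions identifies $H^*(G_0;\F_3)$ with $H^*(\Lambda_0;\F_3)$ as modules over $Q=G/G_0\cong\Lambda/\Lambda_0$. Now $Q$ is a group of orientation-preserving isometries of the closed surface $\Lambda_0\backslash\mathbb H^2$. It therefore acts faithfully on $H^1$ and trivially on $H^2$. Hence conjugation in $G$ embeds $Q$ in the group of orientation-preserving outer automorphisms of $G_0$. As $G_0$ has trivial centre, $G$ is the preimage of $Q$ in $\Aut(G_0)$. By Nielsen realisation \cite{Ker83}, $G$ is a cocompact Fuchsian group.

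Otherwise $\Lambda$ is a free product of cyclic groups. By \cite{HR85}, every non-trivial finite subgroup of $\widehat\Lambda$ lies, together with its normaliser, in a conjugate of a finite free factor. So the non-trivial finite subgroups of $G$ are cyclic and have finite normalisers.

Write the virtually free group $G$ as the fundamental group of a finite graph of finite cyclic groups, in which the group of each non-loop edge is proper at both ends. The group of a non-loop edge is normalised by the infinite amalgam of the adjacent vertex groups. The group of a loop is normalised by the stable letter, since a finite cyclic group has at most one subgroup of each order. So all edge groups are trivial. Thus $G$ is a free product of finitely many cyclic groups. It is not virtually cyclic, so it is isomorphic to a non-cocompact lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{melnikov}]
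If $G$ can be generated by two elements, the statement is proved in \cite{GKL23}. Otherwise \cite[Theorem 6.1]{JM23} shows that all two-generator subgroups of $G$ are free, and that either $G$ is a surface group or $\widehat G$ is projective.

Assume the latter, so that $\cd_p(\widehat G)\leq1$ for all $p$. A one-relator group whose two-generator subgroups are free has negative immersions \cite{LW22}. It is therefore virtually special \cite{Lin25a}, and hence virtually RFRS \cite{Ago08}. By Theorem \ref{stallings}, $G$ is virtually free. It is torsion-free, so it is free.
\end{proof}

\end{document}
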